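# Coxeter groups with the same finite quotients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine when two finitely generated Coxeter groups have isomorphic profinite completions. This happens exactly when they are related by changes of Coxeter generating set and two explicit moves on diagrams. Each move can change the isomorphism type, so Coxeter groups are not profinitely rigid among themselves. Rigidity holds when the Davis complex has dimension at most 3, and fails in dimension 4. Only finitely many Coxeter groups share a completion, and isomorphism of completions is decidable.

## 1. Introduction

All Coxeter groups are finitely generated. Caprace and Przytycki [CP] proved the twist-rigid case of Mühlherr's Twist Conjecture. Fioravanti [Fi] recently proved the full conjecture, completing the solution of the isomorphism problem for Coxeter groups. A stronger question is whether Coxeter groups can be told apart by their finite quotients, or equivalently by their profinite completions [MV, Question 4.1].

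Call a Coxeter group *rigid* if every Coxeter group with the same finite quotients is isomorphic to it. Rigidity was known for right-angled groups [KW, CHMV1], affine groups [MV, CHMV2, PS] and groups of rank at most 3 [SS, HMV]. The broadest results are due to Hughes, Möller and Varghese [HMV]. They prove rigidity for several further families, including Lannér groups, odd forests and groups with all labels divisible by 4. They prove rigidity up to finite ambiguity for odd, extra-large and hyperbolic FC-type groups. We answer the question for all Coxeter groups.

Let $(W,S)$ be a Coxeter system. For $A\subset S$, write $W_A=\langle A\rangle$, and let $A^\perp$ be the set of elements of $S\setminus A$ commuting with $A$. Two generators are *adjacent* if $m_{st}<\infty$. *Components* refer to this relation.

**Dilation.** Let $X\subset S$ be irreducible affine with $|X|\ge3$. For a component $Z$ of $S\setminus(X\cup X^\perp)$, let $\partial Z$ be the set of elements of $X$ adjacent to some element of $Z$. Suppose $\partial Z\ne X$ for every $Z$. Write $W_X=\Lambda\rtimes W_0$, where $\Lambda$ is the translation lattice. Take $k\ge1$ prime to $|W_0|$ and put $\delta_k(\lambda,w)=(k\lambda,w)$. Some $W_X$-conjugate $j_Z$ of $\delta_k$ maps $\partial Z$ into $X$ (Lemma 2.1). Reattach each $Z$ along $j_Z$: the new label between $y\in Z$ and $j_Z(s)$ is $m_{ys}$ for $s\in\partial Z$, and the other labels between $Z$ and $X$ are $\infty$.

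**Regluing.** Let $S=A_1\cup\dots\cup A_l$, where for $i\ne j$ we have $A_i\cap A_j=C$ and no element of $A_i\setminus C$ is adjacent to one of $A_j\setminus C$. Let $O_i$ be the group of permutations of $C$ induced by conjugation in $W_{A_i}$. Choose permutations $\pi_1,\dots,\pi_l$ of $C$ with
$$\pi_j\in\langle O_1,\dots,O_l\rangle\cap\langle\pi_1O_1\pi_1^{-1},\dots,\pi_lO_l\pi_l^{-1}\rangle\quad\text{for all }j.\tag{1}$$
Glue the diagrams $A_i$ together again, identifying $c\in C\subset A_i$ with $\pi_i(c)$.

**Theorem A.** *Two Coxeter groups have the same finite quotients if and only if one is obtained from the other by a finite sequence of dilations, regluings and changes of Coxeter generating set.*

**Theorem B.** *There are non-isomorphic Coxeter groups with the same finite quotients. They can be chosen of rank 7 with 4-dimensional Davis complexes, or to be Gromov hyperbolic. The number of Coxeter groups with the same finite quotients is unbounded.*

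**Theorem C.** *A Coxeter group is rigid if it has a Coxeter generating set satisfying one of the following.*

1. *The Davis complex has dimension at most 3, that is, spherical subsets have at most three elements.*
2. *All finite labels are even.*
3. *All labels are finite.*

Case 1 includes all odd groups, all large-type groups, and all finitely generated discrete reflection groups of $\mathbb H^2$ and $\mathbb H^3$. Its dimension bound is sharp by Theorem B.

**Theorem D.** *Only finitely many Coxeter groups have a given profinite completion. It is decidable whether two Coxeter matrices define groups with the same finite quotients.*

The main tool is an approximation theorem (§§4–5): every homomorphism from a Coxeter group to $\widehat W$ is a limit of homomorphisms to $W$. Given $\widehat{W'}\cong\widehat W$, it yields embeddings of $W'$ as reflection subgroups of $W$. In §6 we enlarge these subgroups, one move at a time, until they equal $W$. The Twist Conjecture is not used.

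Bars denote closures in a profinite completion.

## 2. The moves and the examples

**Lemma 2.1.** *Dilations are well defined and preserve the set of finite quotients.*

*Proof.* Let $W_X$ act on Euclidean space, with $W_0$ fixing the origin. Then $\delta_k$ is conjugation by the homothety of ratio $k$. The stabiliser of a vertex $v$ of the fundamental alcove is
$$F_v=\{(v-wv,w):v-wv\in\Lambda\}.$$
Summing over $F_v$ gives $|F_v|v\in\Lambda$, so $|W_0|v\in\Lambda$. Hence $\delta_k(F_v)=F_{kv}$, and the homothety takes the corner of the alcove at $v$ to the corner of an alcove at $kv$. This gives $j_Z$.

The group $W$ is a tree of groups with centre $W_X\times W_{X^\perp}$ and leaves $W_{Z\cup\partial Z\cup X^\perp}$. The dilated group arises by composing the attaching maps with $\delta_k$. Choose a unit $u\in\widehat{\mathbb Z}$ congruent to $k$ modulo $|W_0|$. Then $\delta_u$ is an automorphism of $\widehat{W_X}$. On $F_v$ it equals $\delta_k$ followed by conjugation by $(u-k)v\in\widehat\Lambda$. So a surjection from either group to a finite group gives one from the other: precompose with $\delta_u^{\pm1}$ on the centre and conjugate the leaves accordingly. ∎

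**Lemma 2.2.** *Regluings preserve the set of finite quotients.*

*Proof.* By (1), the groups $\langle O_i\rangle$ and $\langle\pi_iO_i\pi_i^{-1}\rangle$ coincide; call this group $O$. Thus the inverse of a regluing is a regluing. It suffices to show that the reglued group surjects onto each finite quotient $Q$ of $W$ in which $C$ injects.

Let $M_i\le Q$ be the image of $\{w\in W_{A_i}:wCw^{-1}=C\}$. The group $M=\langle M_1,\dots,M_l\rangle$ surjects onto $O$. We use the counting proof of Gaschütz's lemma. For $\rho\in O^l$ and a subgroup $L\le M$ surjecting onto $O$, count the lifts $(g_i)\in M^l$ of $\rho$ with $g_iM_ig_i^{-1}\le L$ for all $i$. Left multiplication by $L^l$ shows that this number is independent of $\rho$. Now restrict to those $\rho$ with $\langle\rho_iO_i\rho_i^{-1}\rangle=O$. By induction on $|L|$, the number of lifts with $\langle g_iM_ig_i^{-1}\rangle=L$ is also independent of $\rho$.

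For $L=M$ and $\rho=1$ this number is positive. So $(\pi_i)$ has a lift with $\langle g_iM_ig_i^{-1}\rangle=M$. Sending $a\in A_i$ to $g_iag_i^{-1}$ defines a homomorphism on the reglued group. Its image contains $M$, hence every $g_i$, hence all of $Q$. ∎

For related constructions with amalgams of finite groups, see [GZ].

*Proof of Theorem B.* Let $p\ge5$ be prime. Let $X=\{s_i:i\in\mathbb Z/p\}$ have type $\tilde A_{p-1}$, and put $F_i=\langle X\setminus\{s_i\}\rangle$. For $j\neq0$, define $G_j$ by adding generators $y,z$ with
$$m_{ys_i}=7\ \ (i\ne0),\qquad m_{zs_i}=7\ \ (i\ne j),$$
all other new labels being $\infty$. The type of a vertex of the tessellation is its class in the weight lattice modulo the root lattice, and $\delta_k$ multiplies types by $k$. So every $G_j$ is a dilation of $G_1$.

We have $G_j=\langle F_0,y\rangle*_{F_0}W_X*_{F_j}\langle F_j,z\rangle$. Its maximal subgroups with property FA are the conjugates of the three vertex groups, and only $W_X$ is virtually abelian. So an isomorphism $G_j\to G_{j'}$ may be assumed to preserve $W_X$. The maximal finite subgroups of $W_X$ that lie in another maximal FA subgroup are the conjugates of $F_0$ and $F_j$. By Bieberbach's theorem, automorphisms of $W_X$ permute the alcoves, so they act on types by $i\mapsto\pm i+c$. Hence $j'=\pm j$. This gives $(p-1)/2$ different groups. For $p=5$ they have rank 7 and dimension 4.

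For the hyperbolic examples, let $V$ have generators $v_i$, $i\in\mathbb Z/21$. The label is 2 at cyclic distance $1,\dots,4$, it is 3 at distance 5, and it is $\infty$ otherwise. Cliques of the adjacency graph are spherical, there is no induced 4-cycle, and no clique separates. So $V$ is hyperbolic and one-ended [Da, Chapters 8 and 12].

Put $C=\{v_0,\dots,v_4\}$. The fixed set of $\langle C\rangle$ in the Davis complex of $V$ is a line. It passes successively through cells of types $\{v_i,\dots,v_{i+4}\}$, each step exchanging $v_i$ for $v_{i+5}$. Hence $N_V(\langle C\rangle)/\langle C\rangle\cong\mathbb Z$, and a generator permutes $C$ as $x=(0\,1\,2\,3\,4)$.

For $j=1,2$, let $E_j=\langle C,y\rangle\cong S_4\times(\mathbb Z/2)^3$, where $m_{yv_0}=m_{yv_j}=3$ and $y$ commutes with the rest of $C$. The normaliser of $\langle C\rangle$ in $E_j$ induces the group generated by $(0\,j)$. Since $\langle x,(0\,j)\rangle=S_5$, the hyperbolic Coxeter groups $V*_{\langle C\rangle}E_j$ differ by a regluing.

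Suppose they are isomorphic. As $V$ is one-ended and $E_j$ is larger than every finite subgroup of $V$, the isomorphism takes the two factors to vertex stabilisers of the corresponding types. These stabilisers meet in an edge stabiliser and generate the group, so the two vertices are adjacent. We may thus assume that the isomorphism preserves both factors. Then $(x,(0\,1))$ is conjugate to $(x^{\pm1},(0\,2))$ in $\operatorname{Aut}\langle C\rangle$. But $x\cdot(0\,1)$ has order 4, while $x^{\pm1}\cdot(0\,2)$ has order 6. ∎

## 3. Walls and cusps

### 3.1. Standard facts

Let $\Sigma$ be the Davis complex of $(W,S)$ with its CAT(0) metric. Its vertices, the elements of $W$, are called *chambers*. We identify a reflection with its wall. Two distinct walls *cross* if their product has finite order. We use the following facts freely; see [Da, De, Dy, Kr].

- A subgroup generated by $l$ reflections is a Coxeter group of rank at most $l$. The walls bounding a component of the complement of its walls form a Coxeter generating set, called a *simple system*. Its simple systems are conjugate, and subsets of simple systems are simple systems. A parabolic subgroup of $W$ contained in it is parabolic in it.
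- Every subgroup has a parabolic closure, which is finite if the subgroup is. Properly nested parabolic subgroups have different ranks. Maximal spherical subsets correspond bijectively to conjugacy classes of maximal finite subgroups.
- If $X\subset S$ is irreducible and non-spherical, then $N_W(W_X)=W_X\times W_{X^\perp}$. Any element conjugating $X$ into $S$ centralises $X$.

Let $(\cdot,\cdot)$ be the Tits form. The root system is discrete, and the non-zero coefficients of a positive root are at least 1 [Br]. Two walls cross exactly when their roots satisfy $|(\alpha,\beta)|<1$, and only finitely many such values occur.

The Tits representation is defined over a ring of algebraic integers. Reducing it modulo 3 shows that
$$s\notin\overline{W_A}\quad\text{for }s\in S\setminus A.\tag{2}$$

**Lemma 3.1.** *Let $X\subset S$ and let $r\notin W_X$ be a reflection. After conjugating $r$ by an element of $W_X$, there is $D\subset X$ with the following properties. The reflections of $W_X$ commuting with $r$ are those of $W_D$. Those crossing $r$ are $W_D$-conjugate into a finite set depending only on $(W,S)$.*

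*Proof.* Let $\alpha$ be the positive root of $r$, chosen of least depth in its $W_X$-orbit. Then $(\alpha,\alpha_s)\le0$ for $s\in X$. Put $D=\{s\in X:(\alpha,\alpha_s)=0\}$. The first assertion follows. For $s\in X\setminus D$ we have $(\alpha,\alpha_s)\le-\varepsilon$, for a uniform $\varepsilon>0$.

Let $\beta=\sum c_s\alpha_s$ be a positive root of $W_X$, not of $W_D$, with $|(\alpha,\beta)|<1$. Then $c_s\le1/\varepsilon$ for $s\notin D$. Choose $\beta$ of least depth in its $W_D$-orbit, so that $(\beta,\alpha_s)\le0$ for $s\in D$. Every term of $1=\sum c_s(\beta,\alpha_s)$ is at most $\varepsilon^{-2}$. Therefore $(\beta,\alpha_s)$ is uniformly bounded below on the support of $\beta$. If $s,t$ do not commute, then $(\beta,\alpha_s)\le c_s-c_t/2$. The support is irreducible and is not contained in $D$, so all coefficients are uniformly bounded. ∎

Proper parabolic subgroups of irreducible affine groups are finite. So there is a constant $\kappa$ with the following property.

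**(3)** *A wall crossing more than $\kappa$ walls of an irreducible affine parabolic subgroup $P$ lies in $P$ or centralises $P$.*

### 3.2. The Niblo–Reeves complex

Let $N$ be the CAT(0) cube complex dual to the walls [NR]. It is locally finite and finite dimensional, and its vertex set contains $W$. A wall is *incident* to a vertex if it is dual to an edge at that vertex. The action of $W$ need not be cocompact, and we must control this failure.

In the rest of §3 and in §4, the letters $P,P'$ denote irreducible affine parabolic subgroups of rank at least 3. The walls of $P$ form finitely many parallel classes, called *directions*. Each is a bi-infinite chain. Let $Z_P$ be the grid of all choices of a gap in each chain, and let $\pi_P:N^{(0)}\to Z_P$ be the natural map.

The *height* of a point of $Z_P$ is its $\ell^1$-distance from $\pi_P(W)$. Points of bounded height form finitely many orbits under the translation lattice $\Lambda_P$. The *heights* of a vertex $x$ are those of the points $\pi_P(x)$. Call $x$ *$P$-deep* if $\pi_P(x)$ has height greater than $\kappa$.

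The convex hull in $N$ of the residue stabilised by $N_W(P)=P\times P^\perp$ is a product $N(P)$, whose first factor is the grid $Z_P$. For $x\in N(P)$ and $z\in Z_P$, let $x[z]$ be obtained by changing the first coordinate to $z$.

**Lemma 3.2.**

1. *If $x$ is $P$-deep, then $x\in N(P)$, and every wall incident to $x$ lies in $P$ or centralises $P$.*
2. *If $x\in N(P)$ is $P'$-deep and $P'\ne P$, then $P$ and $P'$ commute.*
3. *The vertices whose heights are all at most a given constant form finitely many $W$-orbits.*

*Proof.* (1) Let $r$ be incident to $x$, and let $c$ be a chamber incident to $r$. Every other wall separating $x$ from $c$ crosses $r$, so property (3) of $\kappa$ applies to $r$. The gate of $x$ in $N(P)$ is also $P$-deep. Thus no edge leaves $N(P)$ at the gate, and the gate is $x$.

(2) The walls of $P$ incident to $x$ generate $P$. So $P\le P'\times P'^\perp$, and irreducibility gives the claim.

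(3) A maximal cube is determined by its set $M$ of walls. These cross pairwise. It suffices to show that, for maximal cubes at the given vertices, $M$ lies in finitely many conjugacy classes. Split $M$ into commuting subsets $M_0,M_1,\dots,M_l$, where $\langle M_0\rangle$ has no affine factor and the other $\langle M_i\rangle$ are irreducible affine, necessarily of rank at least 3.

There are finitely many conjugacy classes of 2-spherical reflection subgroups without affine factors [Ca, Theorem A(ii)]. Each has finite outer automorphism group [HRT]. Each acts faithfully on the span of its roots modulo the radical, since the kernel is a free abelian normal subgroup. So two generating tuples of reflections with the same Gram matrix differ by an automorphism. Only finitely many Gram matrices occur. Hence $M_0$ lies in finitely many conjugacy classes.

Let $i\ge1$. By [Ca, Theorem D], a chain of roots whose inner products equal 1 lies in an irreducible affine parabolic subgroup. Apply this to a chain of more than $\kappa$ parallel walls of $\langle M_i\rangle$. The walls in the other directions cross this chain and generate $\langle M_i\rangle$. By the choice of $\kappa$ and irreducibility, $\langle M_i\rangle$ lies in that parabolic subgroup. The height bound now leaves finitely many conjugacy classes for $M_i$.

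So for a uniform $c$, the closed convex sets $C_i=\{p\in\Sigma:d(p,rp)\le c\text{ for all }r\in M_i\}$ are non-empty. Each is invariant under the other $M_j$. Inductively, projection to $C_0\cap\dots\cap C_{i-1}$ maps $C_i$ into itself. Thus the $C_i$ have a common point, and we conclude because $W$ acts properly and cocompactly on $\Sigma$. ∎

### 3.3. Types

Let $\Gamma$ be a torsion-free normal subgroup of finite index in $W$. The *type* of a wall is its $\Gamma$-orbit. By Haglund–Wise [HW], every sufficiently small $\Gamma$ has the following properties, which we always assume.

- Distinct walls incident to a common vertex have distinct types.
- If two such walls do not cross, then no $\Gamma$-translates of them cross.
- No element of $\Gamma$ exchanges the sides of a wall.

Let $R$ be the right-angled Coxeter group generated by the set $\Delta$ of types, where two types commute if some walls of those types cross. Reading types along paths from $1$ embeds $N$ as a convex subcomplex of the Davis cube complex of $R$. Call this map $\iota$. Since $w\mapsto(\iota(w),w\Gamma)$ is a homomorphism to $R\rtimes W/\Gamma$, the map $\iota$ extends continuously to $\widehat W\to\widehat R$.

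For $E\subset\Delta$, put
$$\mathcal D(E)=\{(x,y)\in W^2:\iota(x)^{-1}\iota(y)\in R_E\}.$$
These are the pairs separated only by walls with types in $E$. Let $\operatorname{st}(\tau)$ consist of $\tau$ and the types commuting with it. We record two observations.

**(4)** *If a chamber $x$ is incident to a wall of type $\tau$, then a chamber $y$ is incident to the same wall if and only if $(x,y)\in\mathcal D(\operatorname{st}\tau)$.*

**(5)** *If $E$ is the set of types of walls of $xW_Ax^{-1}$, then $y\in xW_A$ if and only if $(x,y)\in\mathcal D(E)$.*

The first follows from the properties of $\Gamma$. For the second, use (2) to take $\Gamma$ so small that $s\notin W_A\Gamma$ for all $A$ and all $s\notin A$. Then no edge of $\Sigma$ leaving $xW_A$ has its type in $E$.

## 4. Approximating configurations

The next proposition is a right-angled analogue of the theorems of Ash and Herwig–Lascar for free groups [HL]. Compare also Shepherd's product separability theorem [Sh].

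**Proposition 4.1.** *Let $R$ be a right-angled Coxeter group on $\Delta$, let $x_1,\dots,x_k\in\widehat R$, and let $U$ be an open normal subgroup. There are $x_a'\in R\cap x_aU$ such that $x_a'^{-1}x_b'\in R_E$ whenever $E\subset\Delta$ and $x_a^{-1}x_b\in\overline{R_E}$.*

*Proof.* We induct on $|\Delta|$. Fix $v\in\Delta$, and put $R_0=R_{\Delta\setminus v}$ and $L=v^\perp$. Let $K$ be the kernel of the retraction $\widehat R\to\widehat R_0$. Write $x_a=n_ay_a$ with $n_a\in K$ and $y_a\in\widehat R_0$.

Let $T$ be the tree with vertex set $R/R_0$ and oriented edge set $R/R_L$, where $gR_L$ joins $gR_0$ to $gvR_0$. Let $\widehat T$ be the inverse limit of its quotients by finite-index normal subgroups. Then $H_1(\widehat T;\mathbb F_2)=0$, because the mod 2 homology cover of each quotient is dominated by another quotient. The vertex set of $\widehat T$ is $K$. Its edges at $n$ are labelled by the cosets $\omega=g\overline{R_L}$ with $g\in\widehat R_0$. The edge labelled $\omega$ ends at $nz_\omega$, where $z_\omega=gvg^{-1}$.

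For each triple $j=(a,b,E)$ with $x_a^{-1}x_b\in\overline{R_E}$, let $Y_j$ be the closed connected subgraph determined by $x_a\overline{R_E}$. It contains $n_a$ and $n_b$. It is a single vertex if $v\notin E$. Otherwise its edge labels have representatives in $y_a\overline{R_{E\setminus v}}$.

By Mayer–Vietoris, non-empty intersections of the $Y_j$ are connected, hence acyclic. So the nerve of any subfamily has the homology of its union, which vanishes in positive degrees. The nerve of the whole family is therefore the flag complex of a chordal graph. By [Ga], its maximal cliques are the vertices of a finite tree in which the cliques containing any given $j$ form a subtree. For each maximal clique $u$, choose a vertex $n_u\in\bigcap_{j\in u}Y_j$. Every $n_a$ is among these, because of the triple $(a,a,\emptyset)$.

For an edge $uu'$ of this finite tree, $n_u^{-1}n_{u'}$ is congruent modulo $U$ to a finite product of elements $z_\omega$, where each $\omega$ labels an edge of $\bigcap_{j\in u\cap u'}Y_j$. (An empty intersection means $\widehat T$.) For each such $\omega$ choose a representative $g_\omega$. For each $j=(a,b,E)\in u\cap u'$ choose also a representative $g_{\omega,j}\in y_a\overline{R_{E\setminus v}}$.

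Apply the inductive hypothesis to all the $y_a$, $g_\omega$ and $g_{\omega,j}$. The resulting elements satisfy
$$z'_\omega:=g'_\omega vg_\omega'^{-1}=g'_{\omega,j}vg_{\omega,j}'^{-1}\in y_a'R_Ey_a'^{-1}.$$
Approximate one $n_u$ by an element of $R$, and define the other $n'_u$ along the finite tree using the products of the $z'_\omega$. For each triple $(a,b,E)$ we get $n_a'^{-1}n_b'\in y_a'R_Ey_a'^{-1}$ and $y_a'^{-1}y_b'\in R_E$. Take $x_a'=n_a'y_a'$. ∎

**Theorem 4.2.** *Given $x_1,\dots,x_k\in\widehat W$, there are $x_a'\in W\cap x_a\overline\Gamma$ such that $(x_a',x_b')\in\mathcal D(E)$ whenever $(x_a,x_b)\in\overline{\mathcal D(E)}$.*

*Proof.* We close up the cusps of $N/\Gamma$ to obtain a finite $R$-set, in the manner of the Haglund–Wise canonical completion. We then show that a shortest solution stays out of the cusps.

**Constants.** Let $P$ range over representatives of the finitely many $\Gamma$-conjugacy classes, and put $L_P=\Gamma\cap\Lambda_P$. Choose $m\ge1$ such that shifting any direction by $m$ walls preserves types. Choose a finite set $C_P$ of representatives for the $L_P$-orbits of points of height at most $\kappa$.

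Consider the systems of equations in unknowns $\lambda_1,\dots,\lambda_k\in L_P$ of the form
$$(c_a+\lambda_a)(d)-(c_b+\lambda_b)(d)=e_{abd}.\tag{6}$$
Here $c_a\in C_P$, the integers $e_{abd}$ satisfy $|e_{abd}|\le m$, and $(a,b,d)$ runs over some set of triples with $d$ a direction. There are finitely many such systems. Choose $K$ such that each solvable one has a solution with $\sum_{a,b}\operatorname{dist}(c_a+\lambda_a,c_b+\lambda_b)\le K$. Then choose a multiple $n$ of $m$ so divisible that:

(i) each system (6) that is solvable modulo $n$ is solvable;

(ii) points of $Z_P$ of height at most $\kappa+K+1$ that are congruent modulo $n$ lie in the same $L_P$-orbit.

**A finite $R$-set.** A *shift* replaces a $P$-deep vertex $x$ by $x[z]$, where $z\equiv\pi_P(x)\pmod n$. By Lemma 3.2(2), it affects neither the set of other $P'$ for which the vertex is deep nor the corresponding coordinates. Let $q:N^{(0)}\to\Omega$ be the quotient by the equivalence relation generated by $\Gamma$ and all shifts. By Lemma 3.2(3), $\Omega$ is finite.

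Call a vertex *reduced* if no shift decreases the set of $P$ for which it is deep. Every vertex can be shifted to a reduced one. By (ii), the coordinates made non-deep in this process are unique up to $L_P$. So equivalent reduced vertices differ only by $\Gamma$ and by shifts that preserve deepness. In particular, a vertex with all heights at most $\kappa+K+1$ is reduced, and two equivalent such vertices lie in one $\Gamma$-orbit.

Suppose $x$ is incident to a wall of type $\tau$, and write $x\tau$ for its neighbour across that wall. By Lemma 3.2(1), any shift $x'$ of $x$ is also incident to a wall of type $\tau$. The vertices $x\tau$ and $x'\tau$ differ by a shift or, by (ii), by an element of $L_P$. So $q(x\tau)=q(x'\tau)$.

Say that $\tau$ is *present* at $\omega\in\Omega$ if some representative $x$ is incident to a wall of type $\tau$. Every reduced representative then is. Put $\omega\tau=q(x\tau)$ in that case, and $\omega\tau=\omega$ otherwise. This is an involution of $\Omega$.

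Let $\sigma,\tau$ be commuting types. If both are present at $\omega$, they span a square at a reduced representative. If only $\tau$ is present at $\omega$, then $\sigma$ is not present at $\omega\tau$, since otherwise a square there would make it present at $\omega$. In every case $\omega\sigma\tau=\omega\tau\sigma$. So $R$ acts on $\Omega$. Put $\Theta(g)=q(1)g$, so that $\Theta\circ\iota=q$.

**A shortest solution.** Pick chambers $w_a\in x_a\overline\Gamma$. Proposition 4.1, applied to the $\iota(x_a)$, gives $g_a\in R$ with $\Theta(g_a)=q(w_a)$ and with $g_a^{-1}g_b\in R_E$ for all the required triples. Choose such a tuple minimising $\sum\operatorname{dist}(g_a,g_b)$. Let $Q$ be its convex hull in the cube complex of $R$.

For every edge $(g,g\tau)$ of $Q$, the type $\tau$ is present at $\Theta(g)$. Otherwise, multiply the $g_a$ on one side of the dual hyperplane on the left by $g\tau g^{-1}$. This preserves each $\Theta(g_a)$ and deletes a letter from some of the reduced words $g_a^{-1}g_b$, contradicting minimality.

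**Claim.** *For $g\in Q$, the class $\Theta(g)$ has a representative with all heights at most $\kappa+K$.*

Let $x$ be a reduced representative, and suppose it is $P$-deep. After translating by $\Gamma$, we may assume $P$ is one of our representatives. The grid $\{x[z]\}$ has a convex copy $F$ through $g$, with the same edge labels. Identify $F$ with $Z_P$. Let $p_a\in F\cap Q$ be the gate of $g_a$.

First, $p_a$ is congruent modulo $n$ to a point of height at most $\kappa$. If not, $x[p_a]$ is reduced and $P$-deep. Follow a geodesic from $p_a$ to $g_a$. Each letter is present, so by Lemma 3.2(1) it comes from a wall in $P$ or a wall centralising $P$. Inductively we remain in a parallel copy of $F$, with a reduced representative of $P$-coordinate $p_a$. Indeed, a wall of $P$ would give a hyperplane crossing $F$, which a geodesic from the gate cannot cross. Thus $q(w_a)$ has a $P$-deep reduced representative, which is impossible.

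Write $p_a\equiv c_a+\lambda_a\pmod n$. Form the system (6) with $e_{abd}=p_a(d)-p_b(d)$, using all triples for which this has absolute value at most $m$. By (i) there are points $p'_a\in c_a+L_P$ with these same differences and with $\sum\operatorname{dist}(p_a',p_b')\le K$. Put $g_a'=p_a'p_a^{-1}g_a$. Since $\Theta(p_a')=\Theta(p_a)$, we have $\Theta(g_a')=\Theta(g_a)$.

Fix $a,b$. The hyperplanes separating $F$ from both $g_a$ and $g_b$ cross all those separating $p_a$ from $p_b$. They give a common prefix $c$, with $p_a^{-1}g_a=cy_a$ and $p_b^{-1}g_b=cy_b$, and a reduced expression
$$g_a^{-1}g_b=y_a^{-1}\Big(\prod_d u_d\Big)y_b.$$
Here $u_d$ is the word read in direction $d$ from $p_a$ to $p_b$, and its letters commute with $c$. Let $u_d'$ be the corresponding word for $p_a',p_b'$. If $u_d$ has length at most $m$, then $u_d'=u_d$. Otherwise $u_d$ already contains every letter of direction $d$. Hence $g_a'^{-1}g_b'=y_a^{-1}(\prod u'_d)y_b$, and it involves no new letters.

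Minimality now gives $\sum\operatorname{dist}(p_a,p_b)\le K$. The point $g$ lies in the convex hull of the $p_a$, so it is within $K$ of $p_1$. Thus a shift reduces the $P$-height of $x$ to at most $\kappa+K$. Doing this for each $P$ proves the claim.

**Conclusion.** By the claim and (ii), the labels of any path in $Q$ from $g_1$ can be followed in $N$ from $w_1$, through vertices of heights at most $\kappa+K$. Since $\iota$ is injective, the endpoint in $N$ depends only on the endpoint in $Q$. The endpoint $x_a'$ corresponding to $g_a$ lies in $\Gamma w_a$, and $\iota(x_a')^{-1}\iota(x_b')=g_a^{-1}g_b$. ∎

## 5. Torsion and homomorphisms

We control torsion in $\widehat W$ by cohomology, an idea used in [BZ, HMV]. For $B\subset E\subset\Delta$, let $U(B,E)$ be the set of points $p\in\Sigma$ such that the set of types of walls through $p$ contains $B$ and is contained in $E$. Its components are convex.

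**Lemma 5.1.** *For every prime $\ell$ and every $i>0$,*
$$\varinjlim_{\Gamma'}H^i(U(B,E)/\Gamma';\mathbb F_\ell)=0,$$
*where $\Gamma'\le\Gamma$ runs over the finite-index normal subgroups of $W$.*

*Proof.* We induct on $|E\setminus B|$. If $B=E$, the components are bounded and have trivial $\Gamma$-stabilisers, so the quotient has contractible components.

Otherwise take $\tau\in E\setminus B$. Put $U=U(B,E)$, $U^+=U(B\cup\tau,E)$ and $U^-=U(B,E\setminus\tau)=U\setminus U^+$. Components of $U$ contained in $U^+$ are covered by induction, so discard them. In the others, $U^+$ is a two-sided locally bicollared hypersurface, since walls are linear in each cell. We get exact sequences
$$H^{i-1}(U^+/\Gamma')\to H^i(U/\Gamma')\to H^i(U^-/\Gamma').$$
This settles $i\ge2$. For $i=1$, we may assume that the class is dual to a locally constant function $c$ on $U^+/\Gamma'$.

We claim that there is $\Gamma''\le\Gamma'$ such that $c(p)=c(p')$ whenever $p,p'\in U^+$ lie in one component of $U$ and their $\tau$-walls lie in one $\Gamma''$-orbit. It suffices to consider centres of cells $p=xp_0$ and $p'=x'p_0'$, where $x,x'\in W$ and $p_0,p_0'$ are centres of cells containing $1$. By (4), they lie in one component of $U$ exactly when $(x,x')$ belongs to $\mathcal D(E)$ and to $\mathcal D(\operatorname{st}\sigma)$ for all $\sigma\in B$. They lie on the same $\tau$-wall exactly when $(x,x')\in\mathcal D(\operatorname{st}\tau)$.

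If the claim fails for every $\Gamma''$, a limit of counterexamples lies in the closure of each of these sets. Theorem 4.2, applied with $\Gamma'$, then gives two points in one component of $U^+$ with different values of $c$. This is absurd.

By the claim, on each component of $U/\Gamma''$ our class is the restriction of a class in $H^1(\Sigma/\Gamma'')=\operatorname{Hom}(\Gamma'',\mathbb F_\ell)$ dual to walls. Such classes vanish in a further cover. ∎

Let $\widehat\Sigma=\varprojlim\Sigma/\Gamma$, and let $\Sigma_X\subset\Sigma$ be the Davis complex of $W_X$.

**Proposition 5.2.** *Let $F\le\overline{W_X}$ be finite and solvable. Then $F$ is $\overline{W_X}$-conjugate into $W_X$. If $F\le W_X$, its fixed set in $\overline{\Sigma_X}$ is the closure of $\Sigma_X^F$.*

*Proof.* We induct on $|F|$. Take $F_0\lhd F$ of prime index $\ell$. We may assume $F_0\le W_X$. Put $Y=\Sigma_X^{F_0}$, and let $Y_\Gamma$ be its image in $\Sigma/\Gamma$. By induction, $F/F_0$ acts on $\overline Y$, hence on each $Y_\Gamma$.

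Let $E$ be the set of types of walls of $W_X$, and $B$ the corresponding set for the parabolic closure of $F_0$. By (5) and nearest-point projection, a component of $U(B,E)$ deformation retracts equivariantly onto $Y$. So $Y\to Y_\Gamma$ is a covering, and Lemma 5.1 shows that $\varinjlim H^*(Y_\Gamma;\mathbb F_\ell)$ is the cohomology of a point.

For $j>\dim\Sigma$, the localisation theorem of Smith theory gives
$$H^j_{F/F_0}(Y_\Gamma;\mathbb F_\ell)\cong\bigoplus_iH^i(Y_\Gamma^F;\mathbb F_\ell).$$
The direct limit of the left side is $\mathbb F_\ell$. So $\overline Y^F$ is non-empty and connected. Point stabilisers of $\overline{\Sigma_X}$ are $\overline{W_X}$-conjugate into $W_X$, which proves the first assertion. If $F\le W_X$, the image of $Y^F$ is open and closed in each $Y_\Gamma^F$. Connectedness gives the second assertion. ∎

**Theorem 5.3.** *Consider a finite system of conditions on $x_1,\dots,x_k$, each of one of the forms*
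$$x_a=w,\qquad x_a^{-1}x_b\in uW_Av,\qquad x_atx_a^{-1}=x_bt'x_b^{-1},$$
*where $u,v,w,t,t'\in W$, $t^2=t'^2=1$ and $A\subset S$. Every solution in $\widehat W$, with $W_A$ replaced by its closure, is a limit of solutions in $W$.*

*Proof.* Apply Theorem 4.2 with arbitrarily small $\Gamma$. By (5) it preserves conditions $x_a^{-1}x_b\in W_A$. Taking $A=\{s\}$, it preserves $x_a^{-1}x_b=s$. Auxiliary unknowns along galleries therefore handle the constants $u,v$. An auxiliary unknown equal to $1$, followed by a left translation, handles $x_a=w$.

By (4), the theorem also turns a condition $x_a^{-1}x_b\in\overline{C_W(s)}$ with $s\in S$ into its discrete version. With auxiliary unknowns, the same holds for $x_a^{-1}x_b\in\overline{C_W(r)}\,w$, where $r$ is any reflection.

Finally, suppose $g=x_a^{-1}x_b$ conjugates $t'$ to $t$. For $p\in\Sigma^{t'}$, Proposition 5.2 gives $gp\in\overline{\Sigma^t}=\overline{C_W(t)}\,\Sigma^t$. So $g\in\overline{C_W(t)}\,W$. Let $K=\bigcap C_W(r)$, taken over the reflections $r$ in the parabolic closure of $t$. It has finite index in $C_W(t)$. Thus $g\in\overline Kw$ for some $w\in W$ conjugating $t'$ to $t$. Imposing the conditions $x_a^{-1}x_b\in C_W(r)w$ preserves the equation. ∎

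**Corollary 5.4.** *Let $H=W_X$, and let $A$ denote subsets of $X$.*

(a) *Finite tuples of involutions of $H$ that are conjugate in $\overline H$ are conjugate in $H$.*

(b) *A finite set of involutions of $H$ that is $\overline H$-conjugate into $\overline{W_A}$ is $H$-conjugate into $W_A$.*

(c) *Let $(W',S')$ be a Coxeter system. Every homomorphism $f:W'\to\overline H$ is a limit of homomorphisms $f_n:W'\to H$ with the following properties for all $A'\subset S'$. If $f(A')$ is $\overline H$-conjugate into $\overline{W_A}$, then $f_n(A')$ is $H$-conjugate into $W_A$. If $f(A')$ is $\overline H$-conjugate into $H$, then $f_n|_{A'}$ is $\overline H$-conjugate to $f|_{A'}$.*

(d) *Let $t\in\overline H$ and $y\in W$ be involutions with $ty$ of finite order. Then $t$ is a limit of $\overline H$-conjugates $t_n\in H$ such that $t_ny$ has that same order.*

*Proof.* Proposition 5.2 writes each involution of $\overline{W_A}$ as $xtx^{-1}$, with $x\in\overline{W_A}$ and $t\in W_A$. It does the same simultaneously for two involutions generating a finite group. Take as unknowns all these conjugators, together with those in the hypotheses. Require that different expressions for the same involution agree, and that the conjugators lie in the appropriate cosets. Then apply Theorem 5.3. In (c), we use one simultaneous conjugator for each adjacent pair in $S'$, which ensures that the Coxeter relations persist. ∎

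## 6. Proof of Theorem A

Lemmas 2.1 and 2.2 give one implication. For the other, let $\widehat{W'}\cong\widehat W=G$. The system $(W,S)$ stays fixed. We repeatedly use that a closed subgroup of a profinite group is not conjugate to a proper subgroup of itself.

### 6.1. Dense sequences

**Lemma 6.1.** *Let $H\le W$ and $H'\le W'$ be standard parabolic subgroups with $\overline H=\overline{H'}$ in $G$. Then $\overline H$-conjugacy gives a bijection between their conjugacy classes of maximal finite subgroups.*

*Proof.* A finite group has finitely many homomorphisms to $H$ up to conjugacy. By Corollary 5.4(c) and compactness, each finite parabolic subgroup of $H'$ is therefore $\overline H$-conjugate into one of $H$. The same holds with the roles reversed. Now apply Corollary 5.4(b). ∎

A *dense sequence for $W'$* is a sequence of reflection subgroups $W_n\le W$ of bounded rank, each a quotient of $W'$, such that $W_n$ surjects onto any given finite quotient of $W$ for large $n$.

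Such a sequence exists. Approximate $W'\to G$ as in Corollary 5.4(c). By Lemma 6.1 and Corollary 5.4(b), the approximations map maximal finite subgroups onto maximal finite subgroups. Their images are therefore generated by boundedly many reflections.

Take any dense sequence. Finite labels are bounded, so after passing to a subsequence the simple systems of the $W_n$ have a common Coxeter matrix, defining a group $W''$. A subsequence of the maps $W''\to W_n$ converges to a homomorphism with dense image in $G$. This gives surjections
$$\widehat{W'}\to\widehat{W''}\to\widehat W\cong\widehat{W'}.$$
Finitely generated profinite groups are Hopfian, so these are isomorphisms. By residual finiteness, the surjection $W'\to W''$ is an isomorphism too.

Thus **$W'$ has a Coxeter generating set $S'$ and isomorphisms $\varphi_n:W'\to W_n$ that take $S'$ to simple systems and converge to an isomorphism of completions.** We identify $\widehat{W'}$ with $G$ through this limit.

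**Proposition 6.2.** *Either $W'\cong W$, or, after passing to a subsequence and conjugating the $W_n$, there is $X\subset S$ such that:*

1. *$W_X$ is not conjugate into any $W_n$;*
2. *the groups $\langle W_n,W_X\rangle$ are quotients of a group $W^\sharp$ obtained from $W'$ by a change of generating set and one move.*

*Every spherical subdiagram of the system to which the move is applied occurs in $S$. If the move is a dilation, its affine diagram is that of $X$.*

This implies Theorem A. Indeed, $\widehat{W^\sharp}\cong\widehat W$, and the groups $\langle W_n,W_X\rangle$ form a dense sequence for $W^\sharp$. The number of $A\subset S$ for which $W_A$ is conjugate into every term has increased. So the process stops.

The rest of §6 proves the proposition. We work with a minimal parabolic subgroup on which the two structures disagree. Similar strategies appear in [DW] and [Fi].

### 6.2. Tight and full subsets

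We freely pass to subsequences. We also conjugate the $\varphi_n$ by convergent sequences in $W$, adjusting the identification of completions accordingly.

We may assume that, for each $A'\subset S'$, the parabolic closure of $\varphi_n(A')$ is $g_nW_Ag_n^{-1}$, with $A$ fixed and $g_n\to g$. Call $A'$

- *tight* if $\overline{W'_{A'}}=g\overline{W_A}g^{-1}$;
- *full* if $\varphi_n(W'_{A'})$ is parabolic, or equivalently if $\varphi_n(A')$ is conjugate to a subset of $S$.

We may assume that fullness is independent of $n$. For spherical or full $A'$, we may also assume that the tuples $\varphi_n|_{A'}$ are conjugate to each other, and hence conjugate in $G$ to $A'$. Full sets are tight, and subsets of full sets are full. Spherical sets are full by Lemma 6.1 and Corollary 5.4(b).

**Lemma 6.3.** *Suppose $\varphi_n(A')\subset h_nW_Bh_n^{-1}$ for infinitely many $n$, and $W_B$ is $G$-conjugate into $\overline{W'_{A'}}$. Then $A'$ is tight, and for those $n$ the parabolic closure of $\varphi_n(A')$ is $h_nW_Bh_n^{-1}$.*

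*Proof.* In the list $\overline{W'_{A'}},\overline{W_A},\overline{W_B},\overline{W'_{A'}}$, each group is conjugate into the next. So all are conjugate. Corollary 5.4(b) then gives $|A|=|B|$. ∎

The set $S'$ is tight. If it is full, then $W_n=W$ by (2), and $W'\cong W$. Otherwise **let $X'$ be a minimal tight subset that is not full**, and put $H'=W'_{X'}$. Conjugate so that $\varphi_n(H')$ has parabolic closure $H=W_X$ for all $n$. Then $\overline{H'}=\overline H$.

For full $A'\subset X'$, we may assume that the tuples $\varphi_n|_{A'}$ are $H$-conjugate, hence $\overline H$-conjugate to $A'$. By Lemma 6.1 and Corollary 5.4(b), every spherical subset of $X$ is then $\overline H$-conjugate to a subset of $X'$.

Assertion 1 of the proposition holds. If a conjugate of $H$ lay in $W_n$, it would be parabolic there, so it would be conjugate to $\varphi_n(W'_{Y'})$ for a full set $Y'$. The closures of $W'_{Y'}$ and $H'$ would be conjugate. By Corollary 5.4(b), these groups would be conjugate in $W'$, and $X'$ would be full.

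The set $X'$ is irreducible. Suppose it splits into non-empty commuting sets $X_1',X_2'$. Each element of $X$ is $\overline H$-conjugate to an element of $X'$. So it lies in exactly one of the normal subgroups $\overline{W'_{X_i'}}$ of $\overline H$. This splits $X$ into commuting sets $X_1,X_2$, and $\varphi_n(X_i')\subset W_{X_i}\le\overline{W'_{X_i'}}$. By Lemma 6.3 and minimality, $\varphi_n(W'_{X_i'})=W_{X_i}$. Hence $X'$ is full, a contradiction.

So $X$ is irreducible and non-spherical. For $y\in S'\setminus X'$, (2) lets us assume $\varphi_n(y)\notin H$. If $y\in X'^\perp$, the reflection $\varphi_n(y)$ normalises the parabolic closure $H$. Therefore
$$\varphi_n(X'^\perp)\text{ centralises }H.\tag{7}$$

### 6.3. How the rest of the diagram is attached

**Lemma 6.4.** *Let $Z$ be a component of $S'\setminus(X'\cup X'^\perp)$. Its set $\partial Z$ of neighbours in $X'$ is full. In particular, $\partial Z\neq X'$.*

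*Proof.* For $y\in Z$, let $\mathcal R_n(y)$ be the set of walls of $H$ crossing $\varphi_n(y)$. Let $\mathcal R'(y)$ be the set of walls of $H'$ crossing $y$. Since non-zero root coefficients are at least 1, we have $\mathcal R'(y)\subset W'_{\partial Z}$. The elements of $\mathcal R'(y)$ commuting with $y$ lie in $W'_{D'}$, where $D'=X'\cap y^\perp\ne X'$.

Apply Corollary 5.4(a),(d) in $W'$. It shows that every limit of elements $r_n\in\mathcal R_n(y)$ lies in $\overline{\mathcal R'(y)}$. If the $r_n$ commute with $\varphi_n(y)$, the limit lies in $\overline{W'_{D'}}$.

*The group $U_n=\langle\mathcal R_n(y):y\in Z\rangle$ is parabolic.* The chambers incident in $N$ to a wall $r$ form a convex subset of the Cayley graph. It is cut precisely by $r$ and the walls crossing $r$. For two crossing walls these subsets meet. So their union over $r\in\varphi_n(Z)$ is connected. Project it to the residue $H$. The image is a connected subgraph, and the walls dual to its edges are exactly the elements of $\bigcup_y\mathcal R_n(y)$. The walls of a connected subgraph containing $c$, with set of edge labels $A$, generate $cW_Ac^{-1}$. This proves the assertion.

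The group $U_n$ contains $\varphi_n(\partial Z)$. In each finite quotient, its image eventually lies in that of $W'_{\partial Z}$. By Lemma 6.3, $\partial Z$ is tight, with parabolic closure $U_n$.

Likewise, the reflections of $H$ commuting with $\varphi_n(y)$ generate a parabolic subgroup, by Lemma 3.1. The same argument shows that $D'$ is tight, with this subgroup as its parabolic closure. By minimality, $D'$ is full.

*Along a subsequence, $\mathcal R_n(y)\subset\varphi_n(H')$.* By Lemma 3.1, after conjugating in $H$ we may assume that $\varphi_n(W'_{D'})=W_D$ and $\mathcal R_n(y)=\mathcal R$ are independent of $n$. Then $\overline{W'_{D'}}=\overline{W_D}$. The set $\mathcal R$ is a finite union of $W_D$-conjugacy classes, and these have disjoint closures by Theorem 5.3. Also $\mathcal R'(y)$ is a finite union of $W'_{D'}$-classes. So each $r\in\mathcal R$ is $\overline{W_D}$-conjugate to some $r'\in\mathcal R'(y)$. The elements $\varphi_n(r')\in\mathcal R$ converge to $r'$, so they are eventually $W_D$-conjugate to $r$. As $W_D\le\varphi_n(H')$, the assertion follows.

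If $\partial Z=X'$, we now get $H=U_n\le\varphi_n(H')$, so $X'$ is full. Hence $\partial Z$ is a proper tight subset, and it is full by minimality. ∎

### 6.4. The affine case

Suppose $H=\Lambda\rtimes W_0$ is affine of rank at least 3. The lattice $\Lambda$ acts unipotently on the span of the roots of $H$. So a congruence subgroup of sufficiently divisible level meets $H$ inside $|W_0|\Lambda$. Thus $\varphi_n(H')$ surjects onto $H/|W_0|\Lambda$ for large $n$.

Its intersection with $\Lambda$ is then a $W_0$-invariant sublattice of index prime to $|W_0|$. For primes $p\nmid|W_0|$, the module $\Lambda/p\Lambda$ is irreducible, because the reflection representation is absolutely irreducible. So this sublattice is $k\Lambda$, with $k$ prime to $|W_0|$. By Schur–Zassenhaus in $H/k\Lambda$, the group $\varphi_n(H')$ is conjugate to $\delta_k(H)$. Its simple systems are conjugate, so after conjugating we may identify $X'$ with $X$ in such a way that $\varphi_n|_{H'}=\delta_k$.

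By Lemma 6.4, the corresponding dilation of $(W',S')$ is defined. By (7), the identity of $H$ and the restrictions of $\varphi_n$ to the leaves and to $X'^\perp$ define a homomorphism from the dilated group onto $\langle W_n,H\rangle$. Only finitely many Coxeter matrices arise, so one serves along a subsequence. This proves Proposition 6.2 in this case.

### 6.5. Separators

Assume from now on that $H$ is not affine of rank at least 3. Neither is $H'$: otherwise $H$ would be virtually abelian and contain $\mathbb Z^2$.

Let $\mathcal G'$ be the graph on $X'$ whose edges are the full pairs. Let $\mathcal G$ be the graph on $X$ whose edges are the pairs $\overline H$-conjugate to edges of $\mathcal G'$. Both contain all spherical pairs. Let $\psi_n:H\to H'$ approximate the inclusion $H\to\overline{H'}$, as in Corollary 5.4(c). Then $\varphi_n$ and $\psi_n$ take edges to conjugates of edges. By (2), the image of $\psi_n$ lies in no proper parabolic subgroup for large $n$.

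A *separator* is a set of vertices whose removal disconnects the graph. A separator $C$ of $\mathcal G$, with a partition of the remaining components into two non-empty classes, splits $H$ as an amalgam over $W_C$. Let $H'$ act on the Bass–Serre tree through $\varphi_n$. We use the following observation, in the spirit of Mihalik–Tschantz [MT].

**(8)** *If $s,t\in X'$ have no common fixed point, they are separated in $\mathcal G'$ by a set $C'$ with $\varphi_n(C')$ conjugate into $W_C$.*

Indeed, take an edge between their fixed sets, and let $C'$ consist of the generators fixing it. Every other generator has its fixed set on one side of this edge, and generators joined in $\mathcal G'$ have a common fixed point.

Such a pair $s,t$ exists, since otherwise $H'$ would fix a vertex. The same statements hold for $\psi_n$. So one graph has a separator if and only if the other does.

**Lemma 6.5.** *The graphs have separators.*

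*Proof.* Otherwise both are complete. Any two walls of $\varphi_n(X')$ are then incident to a common chamber of $H$. By the Helly property, all of them are incident to one vertex of the Niblo–Reeves complex of $H$. This vertex is not $P$-deep for any $P$, since Lemma 3.2(1) would put $\varphi_n(X')$ in the proper parabolic subgroup $N_H(P)$.

By Lemma 3.2(3), the tuples $\varphi_n|_{X'}$ lie in finitely many $H$-conjugacy classes. So we may assume they are constant. Then $H'\le H$ inside $G$, and $\varphi_n|_{H'}$ is the inclusion.

The same argument for $\psi_n$ shows that $X$ is $\overline H$-conjugate to a tuple in $H'\le H$. By Corollary 5.4(a), this tuple is $H$-conjugate to $X$, so it generates $H$. Thus $H'=H$ and $X'$ is full, a contradiction. ∎

For subsets $A,B$ of $X$ or $X'$, write $A\preceq B$ if $A$ is $\overline H$-conjugate into $\overline{\langle B\rangle}$. For two subsets of the same system, Corollary 5.4(b) shows that this is containment up to discrete conjugacy. Fix a $\preceq$-minimal equivalence class among the separators of both graphs, and call its members *thin*.

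By (8), both graphs have thin separators. Applying (8) to a thin separator of $\mathcal G$ gives a thin separator of $\mathcal G'$. It is tight by Lemma 6.3, hence full. The thin separators of each graph are conjugate to each other. It follows that those of $\mathcal G'$ are all full, that $\varphi_n$ takes them to conjugates of those of $\mathcal G$, and that all thin separators are cliques.

Decompose $\mathcal G$ repeatedly along thin separators into a tree of pieces. To see that this can be continued, suppose a thin separator $D$ separates two vertices of a piece $V$. Paths leaving $V$ can be shortened across the cliques along which $V$ is attached. So $D\cap V$ also separates them, and minimality gives $D\subset V$. We can therefore split $V$ along $D$, and each attaching clique lies in one of the two new pieces.

We end with pieces $V_1,\dots,V_l$, none of which is separated by a thin separator. They express $H$ as a tree of groups whose edge groups are conjugate and are properly contained in the vertex groups. In particular, no vertex group is conjugate into another. Construct pieces $V_i'$ of $\mathcal G'$ in the same way.

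**Lemma 6.6.** *After renumbering, the pieces correspond bijectively, and $\varphi_n(W'_{V_i'})$ is $H$-conjugate to $W_{V_i}$.*

*Proof.* By (8) and minimality, for large $n$ the group $\varphi_n(W'_{V_i'})$ fixes a point in the tree of every thin separator of $\mathcal G$. So does its parabolic closure, a conjugate of some $W_A$. Then no thin separator separates two elements of $A$, so $A$ lies in a piece. The same argument applies to $\psi_n$.

The pieces on each side are pairwise $\preceq$-incomparable. We therefore get a bijection with $V_i'\preceq V_i\preceq V_i'$, and with $\varphi_n(V_i')$ conjugate into $W_{V_i}$. By Lemma 6.3 and the minimality of $X'$, the set $V_i'$ is full and has the stated image. ∎

### 6.6. The regluing

Consider a finite tree of groups, with fundamental group $L$ and Bass–Serre tree $T$. Suppose all edge groups are conjugate to $K$, and $K$ properly contains no conjugate of itself. The natural map $T^K/N_L(K)\to T/L$ is bijective on edges. Its source is connected and its target is a tree, so it is an isomorphism. Hence $T^K$ contains a strict fundamental domain for both actions. If $L_i$ are its vertex groups, then $L$ is the amalgam of the $L_i$ over $K$, and $N_L(K)$ is generated by the $N_{L_i}(K)$.

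Apply this to $H'$ and a thin separator $C'$. We find that $H'$ is the amalgam over $\langle C'\rangle$ of groups $H_i'=\langle h_iV_i'h_i^{-1}\rangle$ with $h_i\in H'$. By conjugacy of simple systems, we can choose $h_i$ with $C'\subset h_iV_i'h_i^{-1}$.

By Lemma 6.4, each $\partial Z$ is a clique, so it lies in a piece. Assign $Z$ to one such piece, and let $Z_i$ be the union of the components assigned to $V_i'$. Put
$$A_i=h_i(V_i'\cup Z_i)h_i^{-1}\cup X'^\perp.$$
The group $W'$ is obtained from $H'\times W'_{X'^\perp}$ by attaching each $\langle A_i\rangle$ along $H_i'\times W'_{X'^\perp}$. So it is the amalgam of the $\langle A_i\rangle$ over $\langle C'\cup X'^\perp\rangle$. Thus $\bigcup A_i$ is a Coxeter generating set. Its spherical subsets are conjugate to subsets of $S'$, and so their diagrams occur in $S$.

Put $C=\varphi_n(C')$, and identify these two sets through $\varphi_n$. In the same way, $H$ is an amalgam over $\langle C\rangle$ of conjugates $H_i$ of the $W_{V_i}$. By Lemma 6.6 and the first paragraph, there are $g_i\in N_H(\langle C\rangle)$ with
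$$g_i\varphi_n(H_i')g_i^{-1}=H_i.$$
After multiplying by an element of $\langle C\rangle$, each $g_i$ preserves the set $C$. Let $\pi_i$ be the induced permutation.

Let $O_i$ be the group of permutations of $C'$ induced by $H_i'$. By the description of the normalisers, $H'$ induces $\langle O_i\rangle$ and $H$ induces $\langle\pi_iO_i\pi_i^{-1}\rangle$. The latter contains each $\pi_j$. The tuples $C'$ and $C$ are $\overline H$-conjugate, so Corollary 5.4(a) shows that these two permutation groups are equal. Thus (1) holds. It persists when we extend the permutations by the identity on $X'^\perp$ and enlarge $O_i$ to the group induced by $\langle A_i\rangle$.

Let $W^\sharp$ be the resulting regluing. By (7), the maps $a\mapsto g_i\varphi_n(a)g_i^{-1}$ on the sets $A_i$ define a homomorphism $W^\sharp\to W$. Its image contains every $H_i$, hence $H$, and so it equals $\langle W_n,H\rangle$. Along a subsequence the $\pi_i$ are constant. This proves Proposition 6.2 and Theorem A. ∎

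## 7. Rigidity, finiteness and decidability

*Proof of Theorem C.* Let $(W,S)$ satisfy one of the hypotheses. We show that the moves supplied by Proposition 6.2 preserve the isomorphism type.

In cases 1 and 2, the affine diagram of a dilation is one of $\tilde A_2,\tilde A_3,\tilde B_3,\tilde C_2,\tilde C_3,\tilde G_2$. For each of these there is $e\in\{3,4,6\}$, dividing $|W_0|$, with $ev\in\Lambda$ for every vertex $v$. Then $k\equiv\pm1\pmod e$. The proof of Lemma 2.1, with $u=\pm1$, gives an isomorphism of the discrete groups.

In case 2, distinct generators are not conjugate. So all $O_i$ are trivial, and regluings change nothing.

In case 1, the $O_i$ fix the non-spherical irreducible factors of $C$ pointwise. So $O=\langle O_i\rangle$ embeds in $S_3$. Multiplying $\pi_i$ on the left by an element of some $\pi_jO_j\pi_j^{-1}$ preserves the isomorphism type, since it amounts to conjugating the $i$-th factor by an element of the $j$-th. We check that these operations reduce $(\pi_i)$ to the trivial tuple.

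This is immediate if $O$ is abelian or some $O_j$ equals $O$. If $O=S_3$ and some $O_j$ has order 3, use that subgroup together with one of order 2. Otherwise every non-trivial $O_i$ has order 2, and the coset $\pi_iO_i$ is determined by the transposition in $\pi_iO_i\pi_i^{-1}$. Identify the three transpositions with $\mathbb F_3$. The operations become $x_i\mapsto-x_i-x_j$, which act transitively on non-constant tuples. The $\pi_i$ with trivial $O_i$ can be changed freely.

In case 3, $W$ has property FA, which is a profinite invariant among Coxeter groups [HMV, Theorem C]. So every system in the sequence has all labels finite. Neither move changes such a diagram. ∎

*Proof of Theorem D.* By Lemma 6.1, the completion determines the number of maximal spherical subsets and the orders of the groups they generate. This bounds the rank and the finite labels, and proves finiteness.

For the algorithm, run two searches in parallel. The first looks for a finite group that is a quotient of exactly one of the two groups. The second enumerates finite sequences of isomorphisms and moves. Isomorphisms of finitely presented groups are recursively enumerable. So are the moves: $j_Z$ is certified by a conjugating element, and (1) by finitely many elements of the $W_{A_i}$. By Theorem A, exactly one search terminates. ∎
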